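\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbV}{\mathbb V}
\newcommand{\bG}{\mathbf G}
\newcommand{\bh}{\mathbf h}
\newcommand{\frA}{\mathfrak A}
\newcommand{\frX}{\mathfrak X}
\newcommand{\fra}{\mathfrak a}
\newcommand{\frb}{\mathfrak b}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frj}{\mathfrak j}
\newcommand{\frm}{\mathfrak m}
\newcommand{\frn}{\mathfrak n}
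\newcommand{\frz}{\mathfrak z}
\newcommand{\tg}{\widetilde{\mathfrak g}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\pdR}{\mathrm{pdR}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\Db}{D^b_{\mathrm{Coh}}}
\newcommand{\sHom}{\mathcal Hom}
\DeclareMathOperator{\Coh}{Coh}
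\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nilp}{Nilp}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Geometric translations and locally algebraic representations]{Geometric translations and locally algebraic representations of $\GL_n(K)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a $p$-adic field. For every $n$ we construct the functor of the analytic categorical $p$-adic Langlands correspondence on the triangulated category generated by the irreducible locally algebraic representations of $\GL_n(K)$, and we prove that it is fully faithful. The main step describes, over each semisimple parameter, the coherent complexes on the stack of $(\varphi,\Gamma_K)$-modules that are annihilated by all changes of weights to the walls. They form the tensor product of the category of coherent complexes on the stack of Weil--Deligne representations with the Lie algebra cohomology of $\GL_n(K)$.
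\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $K$ be an extension of $\Q_p$ of degree $d$ and let $G=\GL_n(K)$. Emerton--Gee--Hellmann predict a functor $\frA_G^{\rig}$ from locally analytic representations of $G$ to coherent complexes on the stack $\frX_n$ of rank $n$ $(\varphi,\Gamma_K)$-modules over the Robba ring \cite[Conj.~6.2.4]{EGH}. Wu asked whether this functor turns translation functors into direct and inverse images along change of weights maps \cite[Question~1.4]{Wu}. In this paper we compute, for all $n$ and $K$, the part of each side that is annihilated by the translations to the walls, and we embed the automorphic part into the spectral one.

\subsection{Locally algebraic representations}
Let $L$ be a large finite extension of $\Q_p$, $\Sigma=\Hom(K,L)$ and $\frg=\mathrm{Lie}(G)\otimes_{\Q_p}L=\prod_{\sigma\in\Sigma}\mathfrak{gl}_n$. Let $V_\lambda$ be the algebraic representation of highest weight $\lambda$. The irreducible admissible locally analytic representations which have the infinitesimal character of $V_\lambda$ and are killed by all translations to the walls are the $\pi\otimes V_\lambda$ with $\pi$ smooth and irreducible (Remark~\ref{rem:tau}). We write $\cD^{\alg}(G)_\lambda$ for the thick subcategory that they generate in the derived category of locally analytic representations (see \S\ref{sec:aut}). Its morphisms are locally analytic Ext groups, so it is larger than the derived category of smooth representations of finite length. The difference is measured by
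\[
\Lambda:=H^*(\frg,L)=\textstyle\bigwedge\,(x_{\sigma,i}\mid \sigma\in\Sigma,\ 1\leq i\leq n),\qquad \deg x_{\sigma,i}=2i-1.
\]
For a dg category $\cC$, let $\cC\otimes\Lambda$ have the objects of $\cC$ and the morphism complexes $\Hom_\cC\otimes_L\Lambda$, and let $\cC_\Lambda$ be its idempotent complete pretriangulated hull.

\subsection{The kernel of geometric translations}\label{subsec:introkernel}
Let $\bh=(h_{\sigma,1}\leq\dots\leq h_{\sigma,n})_\sigma$ be integral Sen weights, with associated weight $\lambda_\bh=(h_{\sigma,n}-(n-1),\dots,h_{\sigma,1})_\sigma$, and let $(\frX_n)^\wedge_\bh$ be the completion of $\frX_n$ along the locus of weight $\bh$. If $\bh$ is regular, Wu constructs for each $\bh'$ a projective change of weights map
\[
f_{\bh,\bh'}:(\frX_n)^\wedge_\bh\longrightarrow(\frX_n)^\wedge_{\bh'}.
\]
We refer to the functors $Rf_{\bh,\bh',*}$ as geometric translations.

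Let $r$ be a semisimple $n$-dimensional representation of the Weil group $W_K$, and let $\Delta_r$ be the corresponding de Rham $(\varphi,\Gamma_K)$-module of weight zero. We denote by $(\frX_n)^\wedge_{\bh,r}$ the completion of $\frX_n$ along the locus of modules of weight $\bh$ whose modification of weight zero has semisimplification $\Delta_r$. Let $\WD_n$ be the stack of Weil--Deligne representations of rank $n$, and let $\Db(\WD_n)_r$ be the category of coherent complexes supported on those with semisimplification $r$.

The de Rham locus of regular weight $\bh$ is a bundle of flag varieties over the analytification of $\WD_n$. Write $\pr$ for its projection and $\iota$ for its closed embedding in $\frX_n$. Let $\cL$ be a tautological line bundle of type $\cO(-\rho)$ on the flag variety (\S\ref{sec:GS}). We put
\[
\Phi:\Db(\WD_n)_r\longrightarrow\Db((\frX_n)^\wedge_{\bh,r}),\qquad \cG\longmapsto \iota_*(\pr^*\cG\otimes\cL).
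\]

\begin{theorem}[Theorem~\ref{thm:kernel}]\label{thm:introkernel}
Let $\bh$ be regular and let $\cK_{\bh,r}\subset\Db((\frX_n)^\wedge_{\bh,r})$ be the common kernel of the functors $Rf_{\bh,\bh',*}$ for non-regular $\bh'$. Then $\Phi$ extends to an equivalence
\[
\big(\Db(\WD_n)_r\big)_\Lambda\simeq\cK_{\bh,r}.
\]
\end{theorem}

There is no condition on $r$. In particular the stacks $\WD_n$ and $\frX_n$ are allowed to be singular along the loci under consideration.

\subsection{The embedding}
Ben-Zvi--Chen--Helm--Nadler constructed a fully faithful functor $\frA^{\sm}$ from smooth representations of $G$ to sheaves on $\WD_n$ \cite{BCHN}. Let $\cD^{\alg}(G)_{\lambda,r}\subset\cD^{\alg}(G)_\lambda$ be generated by the $\pi\otimes V_\lambda$ where $\pi$ has semisimplified Langlands parameter $r$. Our main result is the following.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:intromain}
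Let $n$, $K$ and $r$ be arbitrary, let $\bh$ be regular and let $\lambda=\lambda_\bh$. There is an exact $L$-linear functor
\[
\frA:\cD^{\alg}(G)_{\lambda,r}\longrightarrow\Db((\frX_n)^\wedge_{\bh,r})
\]
with the following properties.
\begin{enumerate}
\item It is fully faithful.
\item $\frA(\pi\otimes V_\lambda)\simeq\iota_*(\pr^*\frA^{\sm}(\pi)\otimes\cL)$, functorially in $\pi$.
\item $\frA\circ T_\lambda^{\lambda_{\bh'}}\simeq Rf_{\bh,\bh',*}\circ\frA$ for every $\bh'$. Both sides vanish if $\bh'$ is not regular.
\end{enumerate}
\end{theorem}

Different pairs $(\lambda,r)$ give orthogonal categories on one side and disjoint loci on the other. The theorem therefore identifies all locally analytic Ext groups between locally algebraic representations of finite length, together with their Yoneda products, with Ext groups of coherent sheaves. Property (2) is the compatibility with the smooth correspondence required in \cite[Conj.~6.2.4]{EGH}, up to the normalization of the line bundle.

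The categorical conjecture is known for $n=1$, in a modified form, by Rodrigues Jacinto--Rodr\'iguez Camargo \cite{RJRC}. Its Banach version for $\GL_2(\Q_p)$ is the subject of the work of Dotto--Emerton--Gee \cite{DEG}. Wu's theorem treats translations of the universal $(\varphi,\Gamma)$-module for $\GL_2(\Q_p)$. For general $n$, Mikami proved that $\frX_n$ is a normal local complete intersection Artin stack \cite{Mik}; we do not need this result.

\begin{remark}\label{rem:scope}
We do not construct $\frA_G^{\rig}$ outside $\cD^{\alg}(G)_\lambda$, and Wu's question is answered only on this category. The functor $\frA$ depends on auxiliary choices (the derivations of Theorem~\ref{thm:jacobian}), although its restriction in (2) does not. It matches generalized infinitesimal characters with Sen weights; we make no claim of linearity over the centre of $U(\frg)$. Finally, some finiteness condition is necessary for (1), because $\frA_G^{\rig}$ is not expected to be fully faithful on compact inductions \cite[Rem.~6.2.9]{EGH}.
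\end{remark}

\subsection{The method}
The stack $(\frX_n)^\wedge_0$ is smooth, and its de Rham locus is the zero locus of Fontaine's operator $\nu\in\frg$. By the constructions of Shamash and Eisenbud \cite{Sha,Eis}, coherent complexes on $\WD_n$ are then graded matrix factorizations of
\[
w=\textstyle\sum_\sigma\tr(\xi_\sigma\nu_\sigma),
\]
where $\xi\in\frg$ is a variable of degree two. This is a form of linear Koszul duality \cite{MR,Isi}. In regular weight the variable $\xi$ runs over the Springer resolution instead of $\frg$. Consequently the morphisms between $\Phi(\cG)$ and $\Phi(\cG')$ are computed by the Koszul complex of the operators $c_{\sigma,i}=\tr(\xi_\sigma^i)$, of degree $2i$, acting on $\RHom(\cG,\cG')$. Theorem~\ref{thm:introkernel} says that these operators vanish, compatibly with all compositions.

This does not follow from the local model alone, and the arithmetic input is Tate duality. At a point where the partial derivatives of $w$ along the stack vanish, $\xi$ is the de Rham realization of a morphism $D\to D(|\cdot|_K)$ of $(\varphi,\Gamma_K)$-modules. All powers of such a morphism have trace zero, even over a non-reduced base. Hence $c_{\sigma,i}$ is a derivative of $w$ (Theorem~\ref{thm:jacobian}). Integrating the vector fields so obtained, as in Moser's path method \cite{Mos}, we get a formal change of variables that carries $w$ to $w+\sum u_{\sigma,i}c_{\sigma,i}$. Its Koszul dual is the required action of $\Lambda$ on $\Phi$.

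The variable $\xi$ is the one in the theory of singular support \cite{AG}, and its pointwise nilpotence is familiar for $\ell$-adic parameters \cite{BCHN,FS}. The exact sequence to which we apply duality was used for $\GL_2(\Q_p)$ in \cite[\S3.4]{Wu}. On the automorphic side, the comparison of locally analytic Ext groups with Lie algebra cohomology goes back to \cite{CW,ST05,Sch}; see also \cite{BQ}. We only need to carry it out for dg categories.

\subsection{Speculation}
The conjecture of Fargues--Scholze \cite{FS} describes all coherent complexes on $\WD_n$ by sheaves on $\mathrm{Bun}_n$. Theorem~\ref{thm:introkernel} suggests that, in a locally analytic version of that equivalence, the classical correspondence is the common kernel of the translations to the walls. For irreducible $r$ we prove a statement of this kind: $\cK_{\bh,r}$ is equivalent to the direct sum of the locally algebraic blocks of all the extended pure inner forms of $G$ (Corollary~\ref{cor:inner}).

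\subsection{Outline}
Section~\ref{sec:GS} contains two facts on flag varieties. In \S\ref{sec:stack} we present $(\frX_n)^\wedge_{\bh,r}$ by means of a quiver and prove the identity for $w$. The proof of Theorem~\ref{thm:introkernel} occupies \S\ref{sec:mf}. In \S\ref{sec:aut} we treat the automorphic side and prove Theorem~\ref{thm:intromain}. Appendix~\ref{sec:gaga} proves an equivariant GAGA theorem.

\subsection{Notation}
The field $L$ contains a Galois closure of $K$, and is enlarged finitely many times once $r$ is fixed. We put $\bG=\prod_\sigma\GL_{n/L}$, with Lie algebra $\frg$, and $\frz$ is the centre of $\frg$. We identify $\frg$ with its dual by $\langle \xi,\nu\rangle=\sum_\sigma\tr(\xi_\sigma\nu_\sigma)$. The letter $a$ denotes a pair $(\sigma,i)\in\Sigma\times\{1,\dots,n\}$.

For an affinoid $L$-algebra $A$, $\cR_A$ is the Robba ring of $K$ with coefficients in $A$. We write $t$ for Fontaine's element and $\epsilon$ for the cyclotomic character, of weight one. We put $\omega=t^{-1}\cR_L(\epsilon)=\cR_L(|\cdot|_K)$, which has weight zero. The groups $H^i(D)$ are those of the Herr complex of $D$. This complex is perfect over $A$ and commutes with derived base change \cite[Thms.~4.4.3, 4.4.5]{KPX}. For $A=L$ its Euler characteristic is $-d\cdot\mathrm{rank}(D)$, and cup product identifies $H^2(D)^*$ with $\Hom(D,\cR_L(\epsilon))$ \cite{Liu}.

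Derived categories carry their usual dg enhancements. A dg functor is called fully faithful if it induces quasi-isomorphisms on morphism complexes, and we allow quasi-equivalences to be inverted. A fully faithful dg functor from $\cC\otimes\Lambda$ to an idempotent complete pretriangulated dg category extends to an equivalence of $\cC_\Lambda$ with the thick subcategory generated by its image. The Koszul sign rule is in force throughout.

\section{The Grothendieck--Springer resolution}\label{sec:GS}
Let $\cB$ be the flag variety of $\bG$ and let $\cV$ be the vector bundle on $\cB$ with fibre $\frg/\frb$ at a Borel subalgebra $\frb$. The Grothendieck--Springer resolution $\tg\subset\frg\times\cB$ is the zero scheme of the section $\nu\bmod\frb$ of $\cV$. For a standard parabolic subgroup $P$ one defines $\tg_P\subset\frg\times\bG/P$ in the same way.

A simple root $\alpha$ gives a $\mathbf P^1$-bundle $\pi_\alpha:\cB\to\bG/P_\alpha$ and a map $f_\alpha:\tg\to\tg_{P_\alpha}$. We keep these names after base change. We fix a $\bG$-equivariant line bundle $\cL$ on $\cB$ of degree $-1$ on the fibres of every $\pi_\alpha$, for instance the tensor product of the determinants of the proper tautological subbundles.

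\subsection{Sheaves with vanishing direct images}
\begin{proposition}\label{prop:walls}
Let $A$ be a Noetherian $L$-algebra, $\nu\in\frg\otimes A$ and $X_A=\Spec(A)\times_\frg\tg$. Let $\fra\subset A$ be the ideal generated by the coordinates of $\nu$ in $(\frg/\frz)\otimes A$. For a bounded complex $\cF$ of coherent sheaves on $X_A$, the following are equivalent.
\begin{enumerate}
\item $Rf_{\alpha,*}\cF=0$ for every simple root $\alpha$.
\item For every cohomology sheaf $\cE$ of $\cF$, the module $N=\Gamma(X_A,\cE\otimes\cL^{-1})$ is killed by $\fra$, and the natural map $N\otimes_L\cL\to\cE$ is an isomorphism.
\end{enumerate}
\end{proposition}
\begin{proof}
Regard $\cF$ as a complex on $\cB_A$. Then (1) says that $R\pi_{\alpha,*}\cF=0$ for all $\alpha$. As $R^j\pi_{\alpha,*}=0$ for $j>1$, the hypercohomology spectral sequence degenerates, and we may assume that $\cF=\cE$ is a sheaf. Clearly (2) implies (1).

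Assume (1) and put $\cE'=\cE\otimes\cL^{-1}$. The semiorthogonal decomposition of a $\mathbf P^1$-bundle gives $\pi_\alpha^*R\pi_{\alpha,*}\cE'\simeq\cE'$ for all $\alpha$. Compose these functors along a reduced word for the longest element of the Weyl group. The composite is the integral functor whose kernel is the derived direct image of the structure sheaf of a Bott--Samelson variety. This variety is smooth, projective and birational over $\cB\times\cB$, so the kernel is $\cO_{\cB\times\cB}$. Therefore $\cE'\simeq R\Gamma(\cB_A,\cE')\otimes_L\cO_\cB$, and it follows that $N\otimes_L\cO_\cB\to\cE'$ is an isomorphism.

Since $\cE'$ is an $\cO_{X_A}$-module, the map $N\otimes_L\cO_\cB\to N\otimes_L\cV$ given by $\nu$ is zero. The kernel of $\frg\to\Gamma(\cB,\cV)$ is $\frz$, so $\fra N=0$.
\end{proof}

If $\nu$ is nilpotent, then $\fra$ defines the same closed subset as $\nu=0$. Thus on any affinoid chart of $(\frX_n)^\wedge_0$, a complex in regular weight that is killed by the geometric translations to the walls is supported on the de Rham locus. This is why it suffices to work near the points $\Delta_r$.

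\subsection{Functions on the Springer resolution}
We view $\Sym\frg$ as the ring of functions of $\xi\in\frg$, and put $c_a=\tr(\xi_\sigma^i)$ for $a=(\sigma,i)$. By theorems of Kostant and Hesselink \cite{Kos,Hes}, the $c_a$ form a regular sequence, and $\frg\to\Gamma(\cB,\cV)$ induces
\begin{equation}\label{eq:kostant}
\Sym(\frg)/(c_a)_a\xrightarrow{\ \sim\ }R\Gamma(\cB,\Sym\cV).
\end{equation}

\section{The stack near the de Rham locus}\label{sec:stack}
\subsection{Modules of weight zero}
Let $D$ be a $(\varphi,\Gamma_K)$-module over $\cR_A$ whose fibres have all their Sen weights equal to $0$. Fontaine's functor attaches to $D$ a finite projective $A\otimes_{\Q_p}K$-module $D_{\pdR}(D)=\prod_\sigma D_{\pdR}(D)_\sigma$ of the same rank, with a nilpotent endomorphism $\nu$. It is an exact tensor functor and commutes with base change; see \cite{Fon} and \cite[Prop.~A.6]{Wu}. Wu's product formula \cite[Prop.~3.12]{Wu} states that
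\begin{equation}\label{eq:product}
(\frX_n)^\wedge_\bh\simeq(\frX_n)^\wedge_0\times_{\frg/\bG}\tg_{P_\bh}/\bG,
\end{equation}
where $P_\bh$ is the standard parabolic subgroup whose Levi factor is the centralizer of $\bh$. The maps $f_{\bh,\bh'}$ are induced by $\tg\to\tg_{P_{\bh'}}$.

Let $\cT$ be the category of $(\varphi,\Gamma_K)$-modules of weight zero over $\cR_L$. It is stable under extensions, duals and tensor products.

\begin{lemma}\label{lem:T}
The category $\cT$ is abelian, with kernels and cokernels computed in $\cR_L$-modules, and its objects have finite length. We have $H^2(E)=0$ for $E\in\cT$, and $H^0(\omega^{\otimes i})=0$ for $i\geq1$.
\end{lemma}
\begin{proof}
A non-zero submodule of a module of rank one is obtained by multiplying it by an element $\prod_\sigma t_\sigma^{k_\sigma}$ with $k_\sigma\geq0$, and this adds $k_\sigma$ to the $\sigma$-weight \cite[Cor.~6.2.9]{KPX}. Taking determinants, we see that an inclusion between objects of $\cT$ of the same rank is an equality. The image of a morphism in $\cT$ and its saturation both have weight zero, so they coincide. This proves the first assertion.

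A non-zero submodule of $\cR_L(\epsilon)$ has positive weights, so it is not a quotient of $E$. Hence $H^2(E)=0$ by duality. A non-zero map $\cR_L\to\omega^{\otimes i}$ would be an isomorphism, which is impossible as $|\cdot|_K^i\neq1$.
\end{proof}

\begin{lemma}\label{lem:duality}
There is an exact sequence, functorial in $E\in\cT$,
\[
H^1(E)\longrightarrow D_{\pdR}(E)/\nu D_{\pdR}(E)\xrightarrow{\ \partial_E\ }H^2(tE)\longrightarrow0 .
\]
The first map sends an extension $E'$ of $\cR_L$ by $E$ to $\nu(e)$, where $e\in D_{\pdR}(E')$ lifts $1$. Put $\ell=\partial_\omega:D_{\pdR}(\omega)\to H^2(\cR_L(\epsilon))=L$. Then $\phi\mapsto\ell\circ D_{\pdR}(\phi)$ is a bijection from $\Hom(E,\omega)$ to the space of linear forms on $D_{\pdR}(E)/\nu D_{\pdR}(E)$ that vanish on the image of $H^1(E)$.
\end{lemma}
\begin{proof}
Let $(W_e,W_{\dR}^+)$ be the $B$-pair of $E$ \cite{Ber08a}. That of $tE$ is $(W_e,tW^+_{\dR})$. The groups $H^i(E)$ are the continuous Galois cohomology groups of the complex $W_e\oplus W_{\dR}^+\to W_{\dR}$ \cite[\S5]{Nak}. We obtain an exact sequence
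\[
H^1(E)\to H^1(K,W_{\dR}^+/t)\to H^2(tE)\to H^2(E)=0.
\]
Semilinear $\mathbb C_p$-representations with nilpotent Sen operator are equivalent to $K$-vector spaces with a nilpotent endomorphism, and $W^+_{\dR}/t$ corresponds to $(D_{\pdR}(E),\nu)$ \cite{Fon}. Computing extensions of the unit object in the latter category identifies the second term and the first map as stated.

By duality, $\phi\mapsto H^2(t\phi)$ is a bijection $\Hom(E,\omega)\to H^2(tE)^*$. By functoriality, $H^2(t\phi)\circ\partial_E=\ell\circ D_{\pdR}(\phi)$.
\end{proof}

\subsection{A quiver presentation}
We now fix $r=\bigoplus_{j}r_j^{\oplus m_j}$, with the $r_j$ absolutely irreducible and pairwise non-isomorphic. By \cite{Ber08b} and \cite[Prop.~4.1]{BS}, for $L$ large enough there is an exact $L$-linear equivalence between the Weil--Deligne representations whose constituents are among the $r_j$ and the de Rham objects of $\cT$ whose constituents are among certain simple objects $\Delta_j$. We have $\End(\Delta_j)=L$ and $\Delta_r=\bigoplus\Delta_j^{\oplus m_j}$. Recall that an object of $\cT$ is de Rham if and only if $\nu=0$.

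Let $\cT_r\subset\cT$ be the Serre subcategory generated by the $\Delta_j$. Its $\Ext^1$ groups are finite dimensional, and $\Ext^1$ is right exact by Lemma~\ref{lem:T}. Gabriel's theorem on hereditary length categories \cite{Gab} thus gives an $L$-linear equivalence
\[
\bbD:\Nilp(Q)\xrightarrow{\ \sim\ }\cT_r .
\]
Here $Q$ is the Ext quiver of the $\Delta_j$, with path algebra $LQ$, arrow ideal $\frj$, vertex idempotents $e_j$ and simple modules $S_j$, and $\Nilp(Q)$ is the category of finite dimensional $LQ$-modules killed by a power of $\frj$. We write $M_j=e_jM$.

\begin{lemma}\label{lem:trivial}
Let $\cN\subset\Nilp(Q)$ be a full subcategory which contains the $S_j$ and is stable under subquotients and finite direct sums. Let $F$ be an exact $L$-linear functor from $\cN$ to modules over an $L$-algebra, with all $F(S_j)$ projective. Then $F(M)\simeq\bigoplus_jF(S_j)\otimes_LM_j$ functorially in $M$.
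\end{lemma}
\begin{proof}
Let $P_{j,k}$ be the largest quotient of $(LQ/\frj^k)e_j$ that lies in $\cN$. Then $M_j=\varinjlim_k\Hom(P_{j,k},M)$ for $M\in\cN$. The maps $F(P_{j,k+1})\to F(P_{j,k})$ are surjective and $P_{j,1}=S_j$, so we can choose compatible sections $F(S_j)\to F(P_{j,k})$. They define a natural transformation $\bigoplus_jF(S_j)\otimes M_j\to F(M)$ of exact functors, which is bijective on simple objects.
\end{proof}

For a commutative $L$-algebra $A$, let $\Nilp_r(A)$ be the groupoid of $A\otimes LQ$-modules $M$ killed by a power of $\frj$ such that $M_j$ is projective of rank $m_j$ over $A$.

\begin{proposition}\label{prop:quiver}
For affinoid $A$, the functor $\bbD$ extends to an equivalence $\Nilp_r(A)\simeq(\frX_n)^\wedge_{0,r}(A)$ compatible with base change.
\end{proposition}
\begin{proof}
Put $\cP_k=\bbD(LQ/\frj^k)$, which has a right action of $LQ$. For $M\in\Nilp_r(A)$ and large $k$, set
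\[
\bbD(M)=(\cR_A\otimes_{\cR_L}\cP_k)\otimes_{A\otimes LQ}M .
\]
Lemma~\ref{lem:trivial}, applied to the underlying $\cR_L$-module of $\bbD$, shows that $\bbD(M)\simeq\bigoplus_j(\cR_A\otimes_{\cR_L}\Delta_j)\otimes_AM_j$ as an $\cR_A$-module. So $\bbD(M)$ is a $(\varphi,\Gamma_K)$-module of rank $n$. Its formation commutes with base change, and it agrees with the original functor when $A$ is finite over $L$.

Conversely let $D\in(\frX_n)^\wedge_{0,r}(A)$, and let $C_k$ be the Herr complex of $\cP_k^\vee\otimes_{\cR_L}D$. For $x\in\Sp(A)$ write $D_x=\bbD(M_x)$; note that $\frj^nM_x=0$. Let $k\geq n$. The derived fibre of $C_k$ at $x$ has $H^0=M_x$ and $H^2=0$, and the Euler characteristic formula shows that the dimension of its $H^1$ does not depend on $x$. Hence the cohomology of $C_k\otimes^L_AA_{\red}$ is locally free and commutes with base change.

The transition maps on $H^0$ are bijective on fibres. The $H^1$ of the fibre is $\Ext^1_{LQ}(LQ/\frj^k,M_x)$, a quotient of $\Hom_{LQ}(\frj^k,M_x)$, and every such homomorphism vanishes on $\frj^{k+n}$. So the transition map from $k$ to $k+n$ is zero on $H^1(C_k\otimes^L_AA_{\red})$. Put $C=\varinjlim_kC_k$. We have shown that $C\otimes^L_AA_{\red}$ is a finite projective module in degree $0$. As $C$ is bounded and the nilradical of $A$ is nilpotent, $C$ is itself a finite projective $A$-module $M$ in degree $0$, with fibres $M_x$. Since $M$ is finitely generated, $M=\Hom(\cR_A\otimes\cP_k,D)$ for large $k$, and $M\in\Nilp_r(A)$.

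The functor $D\mapsto M$ comes with an evaluation map $\bbD(M)\to D$ and with a unit map $M'\to\varinjlim_k\Hom(\cR_A\otimes\cP_k,\bbD(M'))$. Both are bijective on all fibres, hence bijective. For the first one, note that it is defined over some annulus, and that the inverses of its fibres are defined over the same annulus by \cite[Lem.~2.2.9]{KPX}.
\end{proof}

Let $\bbV$ be the vector space of representations of $Q$ on $(L^{m_j})_j$, and let $H=\prod_j\GL_{m_j/L}$. Let $\widehat{L[\bbV]^H}$ be the completion of the ring of invariants at the origin, with maximal ideal $\frn$, and put
\[
R=L[\bbV]\otimes_{L[\bbV]^H}\widehat{L[\bbV]^H}.
\]
This ring is Noetherian and flat over $L[\bbV]$. Let $\frm\subset R$ be the ideal of the origin; the $\frm$-adic completion of $R$ is the power series ring $L[[\bbV]]$. The isotypic components of $L[\bbV]$ are finite graded $L[\bbV]^H$-modules, so $R$ is the ring of $H$-finite vectors of $L[[\bbV]]$. In particular it is stable under the partial derivatives $\partial_y$, $y\in\bbV$.

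\begin{lemma}\label{lem:nakayama}
Every non-empty $H$-stable closed subset of $\Spec(R)$ contains the origin. Every finite $H$-equivariant $R$-module is $\frm$-adically separated, and has a finite resolution by modules $R\otimes_LU$ with $U$ a finite dimensional representation of $H$.
\end{lemma}
\begin{proof}
If an $H$-stable ideal $I$ satisfies $I+\frm=R$, then $I^H+\frn=R^H$ because $H$ is reductive. As $R^H$ is local, $I=R$. It follows that a finite equivariant module $N$ with $N=\frm N$ vanishes. The Artin--Rees lemma now gives separatedness. Lifting $N/\frm N$ equivariantly to $N$ and iterating, we get a resolution with terms $R\otimes\mathrm{Tor}^R_k(N,L)$. These vanish for $k>\dim\bbV$.
\end{proof}

By Lemma~\ref{lem:trivial} we may fix functorial isomorphisms
\begin{equation}\label{eq:frame}
D_{\pdR}(\bbD(M))_\sigma\simeq\textstyle\bigoplus_jD_{\pdR}(\Delta_j)_\sigma\otimes_LM_j .
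\end{equation}
They extend to $M\in\Nilp_r(A)$, since the natural map $D_{\pdR}(\cP_k)\otimes_{LQ}M\to D_{\pdR}(\bbD(M))$ of finite projective $A$-modules is bijective on fibres. After a choice of bases, \eqref{eq:frame} gives a homomorphism $H\to\bG$.

Fontaine's operator is a natural endomorphism of the right side of \eqref{eq:frame}. By Yoneda's lemma it is a formal sum $\sum_\gamma b_{\gamma,\sigma}\otimes M_\gamma$, where $\gamma$ runs over the paths of $Q$, $M_\gamma$ is the action of $\gamma$, and the $b_{\gamma,\sigma}$ are linear maps between the spaces $D_{\pdR}(\Delta_j)_\sigma$. Paths of length zero do not contribute, as the $\Delta_j$ are de Rham. Evaluating on the universal representation over $\bbV$, we obtain an element
\[
\nu\in(L[[\bbV]]\otimes\frg)^H=(R\otimes\frg)^H,\qquad\nu\equiv0\bmod\frm .
\]
We put
\[
X_0=\Spec(R),\qquad X=X_0\times_\frg\tg,\qquad Y=\{\nu=0\}\subset X_0 .
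\]
We have a closed embedding $\iota:Y\times\cB\to X$ and a projection $\pr:Y\times\cB\to Y$. For a scheme $Z$ of finite type over $R$, let $Z_{(k)}$ be the subscheme defined by $\frn^k$. It is of finite type over $L$. A representation of $Q$ over a field is nilpotent exactly when the invariants of positive degree vanish on it. Thus Proposition~\ref{prop:quiver} and \eqref{eq:product} give, for every $\bh$ and compatibly with changes of weights,
\begin{equation}\label{eq:presentation}
(\frX_n)^\wedge_{\bh,r}\simeq\varinjlim_k\big[(X_0\times_\frg\tg_{P_\bh})_{(k)}^{\an}/H^{\an}\big].
\end{equation}

\begin{definition}
A coherent sheaf on $(\frX_n)^\wedge_{\bh,r}$ is a coherent sheaf on one of the infinitesimal neighbourhoods in \eqref{eq:presentation}, the transition functors being direct images. We write $\Db((\frX_n)^\wedge_{\bh,r})$ for the bounded derived category of this abelian category.
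\end{definition}

Let $D^b\Coh^H(Z)_r\subset D^b\Coh^H(Z)$ be the full subcategory of complexes whose cohomology is killed by a power of $\frn$. By the Artin--Rees lemma it is the bounded derived category of $\varinjlim_k\Coh^H(Z_{(k)})$. For regular $\bh$, Proposition~\ref{prop:gaga} therefore yields
\begin{equation}\label{eq:algebraize}
\Db((\frX_n)^\wedge_{\bh,r})\simeq D^b\Coh^H(X)_r .
\end{equation}
Higher direct images along projective morphisms commute with analytification \cite{Kop}. Each $f_\alpha$ is a change of weights map, and $f_{\bh,\bh'}$ factors through some $f_\alpha$ if $\bh'$ is not regular. So $\cK_{\bh,r}$ corresponds to the common kernel of the $Rf_{\alpha,*}$.

\subsection{The de Rham locus}
\begin{proposition}\label{prop:WD}
\begin{enumerate}
\item The completion of $\WD_n$ along the locus of representations with semisimplification $r$ is $\varinjlim_k[Y_{(k)}/H]$. In particular $\Db(\WD_n)_r\simeq D^b\Coh^H(Y)_r$.
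\item The Koszul complex of $\nu$ on $X_0$ is a resolution of $\cO_Y$, and the Koszul complex of the section $\nu\bmod\frb$ of $\cV$ on $X_0\times\cB$ is a resolution of $\cO_X$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $\cN\subset\Nilp(Q)$ be the subcategory defined by $\nu=0$. It is equivalent to the category of Weil--Deligne representations with constituents among the $r_j$. By Lemma~\ref{lem:trivial}, the space underlying the representation attached to $M$ is functorially $\bigoplus_jr_j\otimes M_j$. The equivalence and this formula extend to unions of finite dimensional objects, and then to such unions with an action of a finitely generated $L$-algebra $A$.

The $A$-points of $\varinjlim_k[Y_{(k)}/H]$ are the $M\in\Nilp_r(A)$ with $\nu=0$, and they are unions of objects of $\cN$. The formula shows that $M$ is finite projective over $A$ if and only if the corresponding Weil--Deligne representation is. It remains to check that a Weil--Deligne representation $\mathcal W$ over $A$ whose fibres have semisimplification $r$ is a union of finite dimensional ones with constituents among the $r_j$. Now $\mathcal W$ is a module over the finitely generated algebra $\mathsf A$ generated by the monodromy operator and a discrete quotient of $W_K$. Let $I$ be the annihilator of $r$ in $\mathsf A$. Then $I^n$ kills all the fibres, so some $I^k$ kills $\mathcal W$. The algebra $\mathsf A/I^k$ is finite dimensional and its simple modules are the $r_j$, as required.

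(2) The stack $\WD_n$ has pure dimension $0$ \cite[\S2]{BG}. By (1), $L[[\bbV]]/(\nu)$ has dimension $\dim H$. The Euler characteristic formula and Lemma~\ref{lem:T} give $\dim\bbV=\dim H^1(\Delta_r^\vee\otimes\Delta_r)=\dim H+dn^2$. So the $dn^2$ coordinates of $\nu$ form a regular sequence at the origin. At a point of $\{0\}\times\cB$, the coordinates of $\nu\bmod\frb$ are part of a sequence obtained from these by an invertible matrix, so they also form a regular sequence. The supports of the higher Koszul homology sheaves thus have closed $H$-stable images in $X_0$ which miss the origin. They are empty by Lemma~\ref{lem:nakayama}.
\end{proof}

\subsection{Invariant polynomials and Tate duality}
Let $S=R\otimes\Sym\frg$, graded with $R$ in degree $0$ and $\frg$ in degree $2$. It contains the $H$-invariant elements
\[
w=\langle\xi,\nu\rangle\quad\text{of degree }2,\qquad c_{\sigma,i}=\tr(\xi_\sigma^i)\quad\text{of degree }2i.
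\]

\begin{theorem}\label{thm:jacobian}
For every $a=(\sigma,i)$ there is an $H$-equivariant $L$-derivation $v_a$ of $S$, of degree $2i-2$, such that
\[
v_a(w)=c_a\qquad\text{and}\qquad v_a(c_{a'})=0\ \text{ for all }a'.
\]
\end{theorem}
\begin{proof}
An element $y\in\bbV$ acts on $S$ by $\partial_y$, and an element $\theta\in\frg$ acts by the adjoint action on $\Sym\frg$. This defines an equivariant map from $S\otimes(\bbV\oplus\frg)$ to the derivations of $S$, and all these derivations kill the $c_{a'}$. Applying them to $w$ we get an $H$-stable homogeneous ideal $J$, generated by the elements $\langle\xi,\partial_y\nu\rangle$ and $\langle\xi,[\theta,\nu]\rangle$. As $H$ is reductive, it suffices to show that $c_a\in J$.

The graded pieces of $S/J$ are $\frm$-adically separated by Lemma~\ref{lem:nakayama}. So it is enough to prove, for each $k$, that $c_a$ vanishes in the Artinian local ring $B=S/(J+(\frm,\frg)^k)$. The map $R\to B$ defines a point $x\in\bbV\otimes B$ and an object $M\in\Nilp_r(B)$. Put $D=\bbD(M)$ and $E=\End_{\cR_B}(D)\in\cT$. By \eqref{eq:frame} we have $D_{\pdR}(E)=\frg_B:=\frg\otimes B$, with Fontaine's operator $[\nu,-]$.

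We first bound the image of $H^1(E)\to\frg_B/[\nu,\frg_B]$. A class in $H^1(E)$ is an extension $D'$ of $D$ by $D$ over $\cR_B$. Its image is the off-diagonal block of Fontaine's operator on $D_{\pdR}(D')$, in any $B\otimes K$-linear splitting. Since $\bbD$ is an equivalence, $D'$ comes from an extension of $M$ by $M$ as $B\otimes LQ$-modules. Such an extension is a point $x+\varepsilon y$ of $\bbV$ over $B[\varepsilon]/\varepsilon^2$, with $y\in\bbV\otimes B$. Its Fontaine operator is $\nu(x+\varepsilon y)$. Hence the image of $H^1(E)$ lies in the $B$-span of the elements $\partial_y\nu$, $y\in\bbV$.

Since $J$ vanishes in $B$, the $B$-linear form $\langle\xi,-\rangle:\frg_B\to B$ kills $[\nu,\frg_B]$ and the image of $H^1(E)$. By Lemma~\ref{lem:duality}, there is a unique morphism $\phi:E\to\omega\otimes_LB$ in $\cT$ such that
\[
\langle\xi,-\rangle=(\ell\otimes1)\circ D_{\pdR}(\phi).
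\]
By uniqueness $\phi$ is $B$-linear. The trace pairing on $E$ is perfect, so $\phi=\tr(\zeta\circ-)$ for a morphism $\zeta:D\to D\otimes_{\cR_L}\omega$ of $(\varphi,\Gamma_K)$-modules over $\cR_B$. Choose a basis $e_\sigma$ of $D_{\pdR}(\omega)_\sigma$ and write $D_{\pdR}(\zeta)_\sigma=\zeta_\sigma\otimes e_\sigma$. The displayed identity says that $\xi_\sigma=\ell(e_\sigma)\zeta_\sigma$.

The trace of the $i$-th iterate $D\to D\otimes\omega^{\otimes i}$ of $\zeta$ lies in $H^0(\omega^{\otimes i})\otimes_LB$, which is zero by Lemma~\ref{lem:T}. Applying $D_{\pdR}$ we find $\tr(\zeta_\sigma^i)=0$. Thus $\tr(\xi_\sigma^i)=0$ in $B$.
\end{proof}

\section{The kernel of geometric translations}\label{sec:mf}
\subsection{Matrix factorizations}
The results of this subsection are versions of the Shamash--Eisenbud construction \cite{Sha,Eis}. We give the proofs, because we use them in the equivariant setting and with several different gradings. For variables $z=(z_1,\dots,z_m)$, let $L[z]^\vee$ be the span of the basis dual to the monomials. It is an $L[[z]]$-module. We denote by $1$ the element dual to the monomial $1$; it is killed by all the $z_j$.

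\begin{lemma}\label{lem:shamash}
Let $A$ be a commutative $L$-algebra graded in even degrees, and let $s_1,\dots,s_m\in A$ be homogeneous elements whose Koszul complex is a resolution of $A/(s)$. Put $\deg z_j=2-\deg s_j$. Let $N$ be a free graded $A$-module and let $\delta=\sum_\beta\delta_\beta z^\beta\in\End_A(N)[[z]]$ be of degree one, with $\delta^2=\sum_js_jz_j$. Then
\[
(N,\delta_0)\longrightarrow\big(N/(s)N\otimes_LL[z]^\vee,\ \delta\big),\qquad v\longmapsto \bar v\otimes1,
\]
is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Let $\eta_j$ be odd variables of degree $\deg s_j-1$. On $C=N\otimes L[z]^\vee\otimes\bigwedge(\eta)$, the operator
\[
\delta+\textstyle\sum_js_j\,\partial/\partial\eta_j-\sum_jz_j\eta_j
\]
has degree one and square zero. Our map is the composite of the inclusion $N\to C$ and of the projection of $C$ which kills the $s_j$ and the $\eta_j$. We use two increasing exhaustive filtrations indexed by $\Z_{\geq0}$.

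Filter by the polynomial degree in $L[z]^\vee$. On the graded pieces, the projection is a sum of copies of the map from the Koszul complex of $s$ on $(N,\delta_0)$ to $(N/(s)N,\delta_0)$. Its cone is the total complex of a finite exact sequence of complexes, so it is acyclic.

Next filter by the sum of the polynomial and exterior degrees. The graded pieces of $C$ are the tensor products of $(N,\delta_0)$ with the homogeneous parts of $(L[z]^\vee\otimes\bigwedge(\eta),\sum z_j\eta_j)$. These parts are acyclic, except for $L\cdot1$. So the inclusion is also a quasi-isomorphism.
\end{proof}

Put $\overline S=S/(c_a)_a$.

\begin{definition}
A \emph{matrix factorization} over $S$ is a pair $E=(S\otimes_LU,\delta)$, where $U$ is a graded algebraic representation of $H$ and $\delta$ is an equivariant $S$-linear endomorphism of degree one with $\delta^2=w$. It is \emph{finite} if $\dim U<\infty$. For two factorizations, $\Hom_S(E,F)$ is a complex with differential $g\mapsto\delta_Fg-(-1)^{\deg g}g\delta_E$. The finite factorizations form a pretriangulated dg category $\MF(S)$, with morphism complexes $\Hom_S(E,F)^H$. We define $\MF(\overline S)$ in the same way and write $\overline E=E\otimes_S\overline S$.
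\end{definition}

We treat two situations together. In the first, $Z=X_0$, $\mathcal U=\cO_Z\otimes\frg$ and $Z'=Y$. In the second, $Z=X_0\times\cB$, $\mathcal U=\cV$ and $Z'=X$. In both, $S$ maps to $\Sym\mathcal U$, and the image of $w$ is the section of $\mathcal U$ which defines $Z'$. In the second situation this map factors through $\overline S$, and we allow factorizations over $\overline S$. Define
\[
\Sh_{Z'}(E)=E\otimes_S\bigoplus_{k\geq0}(\Sym^k\mathcal U)^\vee|_{Z'},
\]
where the $k$-th summand has degree $-2k$ and $S$ acts by contraction. Since $w$ acts as zero, this is a complex of equivariant quasi-coherent sheaves on $Z'$, and $\Sh_{Z'}$ is a dg functor. Let $E_0$ be the complex $(\cO_Z\otimes U,\delta|_{\xi=0})$. By Proposition~\ref{prop:WD} and Lemma~\ref{lem:shamash}, applied locally on $Z$, the natural map
\begin{equation}\label{eq:E0}
E_0\longrightarrow\Sh_{Z'}(E)
\end{equation}
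is a quasi-isomorphism of complexes on $Z$. If $E$ is finite, $\Sh_{Z'}(E)$ is thus a bounded above complex of vector bundles on $Z'$ with bounded cohomology.

\begin{proposition}\label{prop:mf}
\begin{enumerate}
\item $\Sh_Y:\MF(S)\to D^b\Coh^H(Y)$ is an equivalence.
\item $\Sh_X:\MF(\overline S)\to D^b\Coh^H(X)$ is fully faithful.
\item There is a natural quasi-isomorphism $\Sh_X(\overline E)\to\iota_*\pr^*\Sh_Y(E)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $E,F$ be finite, with underlying representations $U_E,U_F$. Choose a truncation $\cF=\tau^{\geq-m}\Sh_{Z'}(F)$ such that $\Sh_{Z'}(F)\to\cF$ is a quasi-isomorphism. The bounded below complex $\sHom(\Sh_{Z'}(E),\cF)$ computes $R\sHom_{Z'}(\Sh_{Z'}(E),\Sh_{Z'}(F))$. Contraction defines a map of complexes on $Z$,
\begin{equation}\label{eq:localhom}
\Sym\mathcal U\otimes_L\Hom_L(U_E,U_F)\longrightarrow\sHom(\Sh_{Z'}(E),\cF),
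\end{equation}
where the differential on the left is given by $\delta_E$ and $\delta_F$.

Filter the source by the powers of the ideal $\Sym^{>0}\mathcal U$. Filter the target by the condition of vanishing on the subcomplex of $\Sh_{Z'}(E)$ formed by the summands of index less than $k$. Both filtrations are finite in each degree and \eqref{eq:localhom} respects them. On the $k$-th graded pieces we obtain the map
\[
\Sym^k\mathcal U\otimes\sHom_Z(E_0,F_0)\longrightarrow\Sym^k\mathcal U\otimes\sHom_Z(E_0,\cF)
\]
induced by \eqref{eq:E0}. So \eqref{eq:localhom} is a quasi-isomorphism. Apply $R\Gamma(Z,-)^H$. The target becomes the complex of morphisms in the equivariant derived category, as $H$ is reductive. The source becomes $\Hom_S(E,F)^H$ in the first situation, and $\Hom_{\overline S}(E,F)^H$ in the second one by \eqref{eq:kostant}. This proves (2) and the full faithfulness in (1).

The essential image of $\Sh_Y$ is triangulated, so for (1) it remains to reach every finite equivariant $\cO(Y)$-module $N$. Choose a finite equivariant resolution $(R\otimes U,\delta_0)$ of $N$ over $R$ (Lemma~\ref{lem:nakayama}). We seek $\delta=\sum_k\delta_k$ with $\delta^2=w$, where $\delta_k$ is an element of degree $1-2k$ of the complex $(\End_R(R\otimes U)\otimes\Sym^k\frg)^H$. The equations are
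\[
[\delta_0,\delta_1]=w,\qquad[\delta_0,\delta_k]=-\textstyle\sum_{0<j<k}\delta_j\delta_{k-j}\quad(k\geq2).
\]
The first is solvable because the coordinates of $\nu$ kill $N$. In the others, the right side is a cocycle of degree $2-2k$ by induction, and $\Ext_R^{<0}(N,N)=0$. For degree reasons $\delta_k=0$ for large $k$. By \eqref{eq:E0}, the resulting factorization is sent to $N$.

The inclusions $(\Sym^k\cV)^\vee\subset(\Sym^k\frg)^\vee\otimes\cO_\cB$ and restriction to $Y\times\cB$ define the map in (3). It is compatible with the two quasi-isomorphisms \eqref{eq:E0}, so it is a quasi-isomorphism.
\end{proof}

\subsection{Deforming the potential}
Let $u_a$ be variables with $\deg u_{\sigma,i}=2-2i$. Choose derivations $v_a$ as in Theorem~\ref{thm:jacobian}, extend them to $S[[u]]$ coefficientwise, and put
\[
\Psi=\textstyle\prod_a\exp(u_av_a),
\]
the product being taken in any fixed order. This is an $H$-equivariant ring automorphism of $S[[u]]$ which respects degrees. Each factor fixes all the $c_{a'}$ and sends $w$ to $w+u_ac_a$. Hence
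\begin{equation}\label{eq:moser}
\Psi(w)=w+\textstyle\sum_au_ac_a .
\end{equation}

\begin{construction}\label{cons:theta}
For $E=(S\otimes U,\delta)\in\MF(S)$, apply $\Psi$ to the matrix coefficients of $\delta$ and put
\[
\Theta(E)=\Big(\overline S\otimes U\otimes L[u]^\vee\otimes\Lambda,\ \ \Psi(\delta)+\textstyle\sum_au_ax_a\Big).
\]
The two terms of the differential have degree one and anticommute, and the second has square zero. By \eqref{eq:moser} the square of the first is $w$, since the $c_a$ vanish in $\overline S$. So $\Theta(E)$ is a matrix factorization over $\overline S$, not finite in general.

For $g\in\Hom_S(E,F)^H$ and $x\in\Lambda$, let $\Theta(g\otimes x)$ be the composite of $\Psi(g)$ with left multiplication by $x$. Because $\Psi$ is a ring homomorphism and $\Lambda$ is graded commutative, $\Theta$ is a dg functor on $\MF(S)\otimes\Lambda$.

The map $j_E:\overline E\to\Theta(E)$, $e\mapsto e\otimes1\otimes1$, is closed, and $\Theta(g\otimes1)\circ j_E=j_F\circ\bar g$.
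\end{construction}

\begin{proposition}\label{prop:theta}
The map $\Sh_X(j_E)$ is a quasi-isomorphism, and the dg functor
\[
\Sh_X\circ\,\Theta:\MF(S)\otimes\Lambda\longrightarrow D^b\Coh^H(X)
\]
is fully faithful.
\end{proposition}
\begin{proof}
We regard $D^b\Coh^H(X)$ as a full subcategory of the derived category of equivariant quasi-coherent sheaves. Filter $L[u]^\vee\otimes\Lambda$ by the sum of the polynomial and exterior degrees. The operator $\sum u_ax_a$ preserves this degree, while $\Psi(\delta)-\delta$ lowers it. So $\Theta(F)$ has an increasing exhaustive filtration, split as graded modules, which starts with $\overline F$. Its other graded pieces are tensor products of $\overline F$ with acyclic complexes of vector spaces, and are therefore contractible. It follows that $j_F$ induces quasi-isomorphisms
\[
\Sh_X(\overline F)\to\Sh_X(\Theta(F)),\qquad\Hom_{\overline S}(\overline E,\overline F)\to\Hom_{\overline S}(\overline E,\Theta(F)).
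\]
Together with Proposition~\ref{prop:mf}(2), this shows that $\Hom_{\overline S}(\overline E,\Theta(F))^H$ computes the morphisms from $\Sh_X(\overline E)\simeq\Sh_X(\Theta(E))$ to $\Sh_X(\Theta(F))$.

It remains to show that $g\otimes x\mapsto\Theta(g\otimes x)\circ j_E$ is a quasi-isomorphism onto this complex. Put $N=\Hom_S(E,F)$. The map in question is obtained by taking $H$-invariants in
\begin{equation}\label{eq:final}
N\otimes\Lambda\longrightarrow N/(c_a)_aN\otimes L[u]^\vee\otimes\Lambda,\qquad g\otimes x\longmapsto\bar g\otimes1\otimes x .
\end{equation}
The differential on the right is $\delta'+\sum u_ax_a$, where $\delta'(g)=\Psi(\delta_F)g-(-1)^{\deg g}g\delta_E$. As an element of $\End_S(N)[[u]]$, the operator $\delta'$ satisfies
\[
\delta'^2=\Psi(w)-w=\textstyle\sum_ac_au_a,
\]
and its constant term is the differential of $N$. Filter both sides of \eqref{eq:final} by the exterior degree. This filtration is finite, and the term $\sum u_ax_a$ disappears on the graded pieces. There \eqref{eq:final} is a sum of copies of the map of Lemma~\ref{lem:shamash}, for $A=S$, the regular sequence $(c_a)$ and the variables $(u_a)$. Hence it is a quasi-isomorphism.
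\end{proof}

\subsection{The kernel}
\begin{theorem}\label{thm:kernel}
For regular $\bh$, the functor $\Phi=\iota_*(\pr^*(-)\otimes\cL)$ extends to an equivalence $(\Db(\WD_n)_r)_\Lambda\simeq\cK_{\bh,r}$. These equivalences are compatible with changes between regular weights.
\end{theorem}
\begin{proof}
By Propositions~\ref{prop:mf} and~\ref{prop:theta}, the formula $E\mapsto\Sh_X(\Theta(E))\otimes\cL$ defines a fully faithful functor $D^b\Coh^H(Y)\otimes\Lambda\to D^b\Coh^H(X)$. Its restriction to $D^b\Coh^H(Y)$ is $\Phi$, by the natural quasi-isomorphisms
\[
\Sh_X(\Theta(E))\longleftarrow\Sh_X(\overline E)\longrightarrow\iota_*\pr^*\Sh_Y(E).
\]
In view of \eqref{eq:algebraize} and Proposition~\ref{prop:WD}, we must show that $\cK_{\bh,r}$ is the thick subcategory generated by $\Phi(D^b\Coh^H(Y)_r)$.

It contains this subcategory by Proposition~\ref{prop:walls}. Conversely let $\cF\in\cK_{\bh,r}$. By the same proposition, each cohomology sheaf of $\cF$ is $N\otimes_L\cL$ for a finite equivariant $R$-module $N$. This module is killed by a power of $\frn$ and by the coordinates of $\nu$ modulo $\frz$. These coordinates and the elements $\tr(\nu_\sigma)\in\frn$ generate the ideal of $Y$. So the finitely many non-zero quotients $\frn^kN/\frn^{k+1}N$ are $\cO(Y)$-modules, and $\cF$ is a successive extension of shifts of objects in the image of $\Phi$.

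The last assertion holds because a change between regular weights is the identity of $X$ in the presentation \eqref{eq:presentation}.
\end{proof}

\section{Locally algebraic representations}\label{sec:aut}
\subsection{Smooth and locally analytic extensions}
In this subsection $G$ may be any inner form of $\GL_n(K)$; we assume that it splits over $L$. Let $D(G)$ be the algebra of $L$-valued locally $\Q_p$-analytic distributions on $G$, and let $D^\infty(G)$ be its quotient of locally constant distributions. Passing to the dual embeds the admissible locally analytic representations fully faithfully in the opposite of the category of all $D(G)$-modules \cite{ST03}. As in \cite{ST05,Sch,BQ}, we take for $\cD(G)$ the opposite of the bounded derived category of $D(G)$-modules, so that
\[
\Ext^k_G(\Pi,\Pi')=\Ext^k_{D(G)}(\Pi'^*,\Pi^*).
\]
Let $\cD^{\sm}(G)$ be the category of complexes with cohomology of finite length in the bounded derived category of smooth representations. Recall that $\cD^{\alg}(G)_\lambda\subset\cD(G)$ is the thick subcategory generated by the $\pi\otimes V_\lambda$ with $\pi$ smooth and irreducible.

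For a complex $M$ of $D(G)$-modules, put $R\Gamma(\frg,M)=\RHom_{D(G)}(D^\infty(G),M)$. By \cite[\S3]{ST05}, restriction to $U(\frg)$ identifies its cohomology with $H^*(\frg,M)$. For a $D^\infty(G)$-module $N$ we have the adjunction
\begin{equation}\label{eq:adjunction}
\RHom_{D(G)}(N,M)=\RHom_{D^\infty(G)}(N,R\Gamma(\frg,M)).
\end{equation}

\begin{lemma}\label{lem:smooth}
Let $\overline G=G/p^\Z$.
\begin{enumerate}
\item For admissible smooth representations $\pi,\pi'$ of $G$, duality induces isomorphisms $\Ext^*_{\sm}(\pi,\pi')\simeq\Ext^*_{D^\infty(G)}(\pi'^*,\pi^*)$. The same holds for $\overline G$.
\item Restriction to $\frg$ gives a quasi-isomorphism of dg algebras $\RHom_{D(\overline G)}(L,L)\simeq\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For a $D^\infty(G)$-module $N$, let $N^{\sm}=\bigcup e_{G_0}N$, where $e_{G_0}$ runs over the idempotents of the compact open subgroups. We have $\Hom_{D^\infty(G)}(N,\pi^*)=\Hom_G(\pi,(N^{\sm})^\vee)$, where $\vee$ is the smooth dual. Both functors in this adjunction are exact, so it passes to derived categories. For $N=\pi'^*$ we have $(N^{\sm})^\vee=\pi'$ by admissibility.

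(2) The group $\overline G$ acts on the reduced Bruhat--Tits building with compact open stabilizers. The chain complex of the building is thus a projective resolution of the trivial smooth representation. The quotient of the building by $\overline G$ is the quotient of a simplex by a finite group, which is acyclic over $L$. With (1), we get $\RHom_{D^\infty(\overline G)}(L,L)=L$.

The group $\overline G$ acts trivially on $H^k(\frg,L)$. This implies that $H^k(\frg,L)$ is a sum of copies of the trivial $D^\infty(\overline G)$-module. Indeed, for a compact open subgroup $G_0$, the algebra $D^\infty(G_0)$ is a product of simple algebras, and its augmentation ideal is generated by the elements $g-1$, for $g$ in a finite set of topological generators of $G_0$.

By d\'evissage, the map $\RHom_{D^\infty(\overline G)}(L,R\Gamma(\frg,L))\to R\Gamma(\frg,L)$ is a quasi-isomorphism. By \eqref{eq:adjunction} it is the restriction map from $\RHom_{D(\overline G)}(L,L)$ to $\RHom_{U(\frg)}(L,L)$. The latter is the Chevalley--Eilenberg dg algebra, which is quasi-isomorphic to its subalgebra $(\bigwedge\frg^*)^\frg=\Lambda$.
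\end{proof}

\begin{proposition}\label{prop:aut}
The functor $\pi\mapsto\pi\otimes V_\lambda$ extends to an equivalence $\cD^{\sm}(G)_\Lambda\simeq\cD^{\alg}(G)_\lambda$. Under these equivalences, the translation $T_\lambda^\mu$ is the identity if $\mu$ is dominant, and zero if $\mu$ is singular.
\end{proposition}
\begin{proof}
Let $\Pi$ be a locally algebraic representation and let $M$ be a $D(G)$-module. Then $\Hom_L(\Pi,M)$ is a $D(G)$-module as follows. Given $\kappa\in D(G)$ and $v\in\Pi$, write $g^{-1}v=\sum_j\phi_j(g)v_j$ on a compact open set supporting $\kappa$, with finitely many locally analytic functions $\phi_j$. Then put $(\kappa f)(v)=\sum_j(\phi_j\kappa)\cdot f(v_j)$. For $M=L$ this is the usual action on $\Pi^*$.

The bifunctor $(\pi,M)\mapsto\Hom_L(\pi\otimes V_\lambda,M)$, for $\pi$ smooth and $M$ a $D(\overline G)$-module, is exact in both variables. It therefore passes to the dg quotients by acyclic complexes \cite{Dri}. Restrict the second variable to the object $L$. By Lemma~\ref{lem:smooth}(2) we obtain a functor $\cD^{\sm}(G)\otimes\Lambda\to\cD(G)$ which sends $\pi$ to $\pi\otimes V_\lambda$. It is enough to check full faithfulness on irreducible $\pi,\pi'$.

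Suppose first that $\lambda=0$. A class $x\in\Lambda^k$ gives a morphism $\pi^*\to\pi^*[k]$, hence by \eqref{eq:adjunction} a morphism $\pi^*[-k]\to R\Gamma(\frg,\pi^*)$. As a $\frg$-module, $\Hom_L(\pi,M)$ is functorially a product of copies of $M$. So the induced map $\pi^*\to H^k(\frg,\pi^*)=\pi^*\otimes\Lambda^k$ is $f\mapsto f\otimes x$. Letting $x$ run over a homogeneous basis, we get an isomorphism
\[
\pi^*\otimes\Lambda\xrightarrow{\ \sim\ }R\Gamma(\frg,\pi^*)
\]
in the derived category of $D^\infty(G)$-modules. Apply $\RHom_{D^\infty(G)}(\pi'^*,-)$. By \eqref{eq:adjunction} and Lemma~\ref{lem:smooth}(1), the map $\Ext^*_{\sm}(\pi,\pi')\otimes\Lambda\to\Ext^*_G(\pi,\pi')$ defined by our functor is bijective.

For general $\lambda$, we have
\[
\Ext^*_G(\pi\otimes V_\lambda,\pi'\otimes V_\lambda)=\Ext^*_{D(G)}(\pi'^*,\pi^*\otimes\End(V_\lambda)).
\]
The complement of the scalars in $\End(V_\lambda)$ is a sum of non-trivial irreducible representations, which have no $\frg$-cohomology. By \eqref{eq:adjunction}, tensoring with $V_\lambda$ is therefore bijective on $\Ext_G^*(\pi,\pi')$. This proves the first assertion.

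The functor $T_\lambda^\mu$ is the tensor product with the irreducible algebraic representation $V$ of extremal weight $\mu-\lambda$, followed by the projection to the generalized infinitesimal character of $\mu$ \cite{JLS}. In our bifunctor it replaces $V_\lambda$ by the corresponding summand of $V_\lambda\otimes V$. This summand is $V_\mu$ if $\mu$ is dominant, and zero if $\mu$ is singular.
\end{proof}

\begin{remark}\label{rem:tau}
Conversely, let $\Pi$ be a topologically irreducible admissible representation with the infinitesimal character of $V_\lambda$ which is killed by all translations to the walls. By the theory of $\tau$-invariants \cite{Vog}, every simple $\frg$-subquotient of $\Pi$ is $V_\lambda$. Let $I$ be the annihilator of $V_\lambda$ in the quotient of $U(\frg)$ by this infinitesimal character. Weyl's theorem gives $I=I^2$. So for a finitely generated $\frg$-submodule $N\subset\Pi$, the module $IN$ has no simple quotient, and it vanishes. Thus $\Pi=\Hom_\frg(V_\lambda,\Pi)\otimes V_\lambda$ is locally algebraic. This is the automorphic counterpart of Proposition~\ref{prop:walls}.
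\end{remark}

\subsection{The embedding}
We return to $G=\GL_n(K)$. The main theorem of \cite{BCHN} for $\GL_n$ provides, over $\mathbb C\simeq\overline\Q_p$, a fully faithful dg functor $\frA^{\sm}$ from the derived category of smooth representations of $G$ to ind-coherent sheaves on $\WD_n$. On a Bernstein block with Hecke algebra $\mathcal H$, it is the tensor product over $\mathcal H$ with a bounded coherent complex whose derived endomorphism algebra is $\mathcal H$. It sends an irreducible representation to a bounded coherent complex supported over its semisimplified Langlands parameter.

The complex and the algebra attached to a given block descend to a finite extension of $\Q_p$. Let $\cD^{\sm}(G)_r\subset\cD^{\sm}(G)$ be generated by the finitely many irreducible representations with semisimplified parameter $r$. After enlarging $L$, we have a fully faithful functor
\begin{equation}\label{eq:BCHN}
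\frA^{\sm}:\cD^{\sm}(G)_r\longrightarrow\Db(\WD_n)_r .
\end{equation}
This is all that we use about it, so the normalization of the local Langlands correspondence plays no role.

\begin{theorem}\label{thm:main}
For regular $\bh$ and $\lambda=\lambda_\bh$, there is a fully faithful functor
\[
\frA:\cD^{\alg}(G)_{\lambda,r}\longrightarrow\cK_{\bh,r}\subset\Db((\frX_n)^\wedge_{\bh,r})
\]
such that $\frA(\pi\otimes V_\lambda)\simeq\Phi(\frA^{\sm}(\pi))$ functorially in $\pi\in\cD^{\sm}(G)_r$, and such that $\frA\circ T_\lambda^{\lambda_{\bh'}}\simeq Rf_{\bh,\bh',*}\circ\frA$ for all $\bh'$. In particular
\[
\Ext^*_G(\pi\otimes V_\lambda,\pi'\otimes V_\lambda)\simeq\Ext^*_{\sm}(\pi,\pi')\otimes\Lambda\simeq\Ext^*\big(\Phi(\frA^{\sm}(\pi)),\Phi(\frA^{\sm}(\pi'))\big),
\]
compatibly with Yoneda products.
\end{theorem}
\begin{proof}
Define $\frA$ as the composite
\[
\cD^{\alg}(G)_{\lambda,r}\simeq\big(\cD^{\sm}(G)_r\big)_\Lambda\longrightarrow\big(\Db(\WD_n)_r\big)_\Lambda\simeq\cK_{\bh,r}.
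\]
The two equivalences are those of Proposition~\ref{prop:aut} and Theorem~\ref{thm:kernel}. The middle functor is induced by \eqref{eq:BCHN}, so it is fully faithful. The value on $\pi\otimes V_\lambda$ is the stated one by construction. If $\bh'$ is regular, both the translation and the change of weights become identity functors under the two equivalences. If $\bh'$ is not regular, the translation vanishes by Proposition~\ref{prop:aut}, and $Rf_{\bh,\bh',*}$ vanishes on $\cK_{\bh,r}$.
\end{proof}

For $j\in\Z$, let $G_j$ be the unit group of the central simple algebra of degree $n$ and invariant $j/n$ over $K$. These are the groups attached to the basic points of $\mathrm{Bun}_n$. If $r$ is absolutely irreducible, let $\pi_j$ be the supercuspidal representation of $G_j$ with parameter $r$, and let $\cD^{\alg}(G_j)_{\lambda,r}$ be the thick subcategory generated by $\pi_j\otimes V_\lambda$.

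\begin{corollary}\label{cor:inner}
If $r$ is absolutely irreducible and $L$ is large enough, then
\[
\bigoplus_{j\in\Z}\cD^{\alg}(G_j)_{\lambda,r}\simeq\cK_{\bh,r}.
\]
\end{corollary}
\begin{proof}
Let $\cC$ be the bounded derived category of $L[[z]]$-modules of finite length. Here $H=\mathbb G_m$ acts trivially on $Y$, and $Y=\Spec L[[z]]$ parametrizes the unramified twists of $r$. So $D^b\Coh^H(Y)_r$ is a direct sum of copies of $\cC$ indexed by the characters of $\mathbb G_m$. The Bernstein block of $\pi_j$ is the category of modules over a Laurent polynomial ring in one variable \cite{SS}, so $\pi_j$ generates a copy of $\cC$ in $\cD^{\sm}(G_j)$. By Proposition~\ref{prop:aut} and Theorem~\ref{thm:kernel}, both sides are equivalent to $\bigoplus_j\cC_\Lambda$.
\end{proof}

\appendix
\section{Equivariant GAGA over the null cone}\label{sec:gaga}
We keep the notation of \S\ref{sec:stack}.

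\begin{proposition}\label{prop:gaga}
Let $Z_0=(X_0)_{(k)}$, and let $Z$ be a closed $H$-stable subscheme of $Z_0\times\bG/P$ for a parabolic subgroup $P$. Then analytification is an equivalence $\Coh^H(Z)\to\Coh^{H^{\an}}(Z^{\an})$.
\end{proposition}
\begin{proof}
We first observe that the invariant integral $\cO(H)\to L$ extends continuously to $\cO(H^{\an})$. It suffices to treat $H=\GL_m$. An analytic function on $H$ is an entire series in the matrix entries and $\det^{-1}$. Let $\mu$ be a monomial of degree $N$ in the entries. The integral of $\mu\det^{-e}$ vanishes unless $N=me$, and then it is the coefficient of $\det^e$ in the isotypic projection of $\mu$. By Schur--Weyl duality, this projection is given by a central idempotent of the group algebra of the symmetric group on $N$ letters. So the integral lies in $\frac1{N!}\Z$ and has absolute value at most $p^N$. This proves continuity.

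Let $q:Z\to Z_0$ be the projection and let $\cE$ be an equivariant coherent sheaf on $Z^{\an}$. Its space of global sections is that of the coherent sheaf $q_*\cE$ on the Stein space $Z_0^{\an}$. It is a Fr\'echet space with a continuous coaction of $\cO(H^{\an})$. Integration gives a continuous projector onto its invariants, functorial in $\cE$.

If $\cE$ is the analytification of an algebraic sheaf, then so is $q_*\cE$ \cite{Kop}, and the algebraic sections form a dense subspace of the analytic ones. Hence the same is true for invariant sections. The invariant algebraic sections form a finite module over the Artinian ring $R^H/\frn^k$, so the two spaces of invariants are equal. Applied to sheaves $\sHom$, this proves full faithfulness.

For essential surjectivity, it is now enough to show that every $\cE$ is a quotient of an algebraic equivariant sheaf. Let $\cO(1)$ be an ample equivariant line bundle on $\bG/P$. By relative GAGA \cite{Kop}, there is an $m$ such that $q^*q_*\cE(m)\to\cE(m)$ is surjective over an affinoid neighbourhood of the origin. Let $U$ be the fibre of $q_*\cE(m)$ at the origin. By Kiehl's Theorem B \cite{Kie}, global sections surject onto $U$, and the projector provides an equivariant section of this surjection. We obtain an equivariant map $U\otimes\cO(-m)\to\cE$ which is surjective over the origin.

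The support of its cokernel has a closed $H$-stable image in $Z_0^{\an}$ which misses the origin. Every point of $Z_0^{\an}$ is a nilpotent representation of $Q$, and is contracted to the origin by a cocharacter of $H$ that splits its radical filtration. So this support is empty.
\end{proof}

\end{document}
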